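\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Localization with Overlapping Single Sites]{Localization for Continuum Bernoulli-Anderson Models with Exponentially Decaying Single Site Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove exponential localization at all energies for one dimensional continuum Anderson models whose single site potential is any non-zero, exponentially decaying function. No condition is placed on its sign, size or rate of decay, or on the periodic background. The coupling constants may have any bounded non-trivial distribution. Although a single site can be reflectionless, we show that the Lyapunov exponent has only isolated zeros. We then show that, for potentials depending exponentially weakly on distant random variables, positivity of the Lyapunov exponent by itself implies localization.
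\end{abstract}

\maketitle

\section{Introduction}

An alloy is commonly modelled by placing copies of an atomic potential at the points of a lattice and weighting them with independent random charges. In a real material the charges take finitely many values, and the potential of an atom reaches past its neighbors. This paper proves localization at all energies for one dimensional models having both features.

We study $H_\omega=-d^2/dx^2+V_\omega$ in $L^2(\R)$, where
\begin{equation}\label{model}
V_\omega(x)=V_{\rm per}(x)+\sum_{n\in\Z}\omega_nf(x-n).
\end{equation}
Here $V_{\rm per}\in L^1_{\rm loc}$ is real and $1$-periodic, and $f$ is real with
\begin{equation}\label{decay}
0<\int_\R e^{a|x|}|f(x)|\,dx<\infty\quad\text{for some }a>0.
\end{equation}
The $\omega_n$ are independent with common law $\mu$, whose support $K$ is compact and has at least two points. After an affine change of the couplings, absorbed in $V_{\rm per}$ and $f$, we have $0,1\in K$. Put $\Omega=K^\Z$, $\p=\mu^\Z$ and $(T\omega)_n=\omega_{n+1}$. We write $\bu=(u,u')^t$, and $U_\omega(x,z)$ for the matrix with $\bu(x)=U_\omega(x,z)\bu(0)$ for all solutions of $-u''+V_\omega u=zu$. The Lyapunov exponent is
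\[
\gamma(E)=\lim_{n\to\infty}\tfrac1n\E\log\|U_\omega(n,E)\|=\inf_{n\ge1}\tfrac1n\E\log\|U_\omega(n,E)\|.
\]

For the discrete Bernoulli-Anderson model, localization is due to Carmona, Klein and Martinelli \cite{CKM}; later proofs include \cite{B1,GoK,JZ}. Damanik, Sims and Stolz \cite{DSS} proved it for \eqref{model} when $f$ is supported in $[-1/2,1/2]$, so that different sites do not overlap. Their result was extended to other concatenations of independent pieces in \cite{B2}. For overlapping sites and singular $\mu$, the methods of \cite{BK,GK} work in any dimension, but for compactly supported $f\ge0$ and near the bottom of the spectrum. The localization results of \cite{KSS,Klopp,LPTV} allow non-compact support but require regularity of $\mu$. Our main result is

\begin{Theorem}[Exponential Localization]\label{main}
Assume \eqref{model} and \eqref{decay}. With probability one the spectrum of $H_\omega$ is pure point, and each eigenfunction $u$, with eigenvalue $E$, obeys
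\begin{equation}\label{rate}
\lim_{|x|\to\infty}\frac{\log|\bu(x)|}{|x|}=-\gamma(E)<0 .
\end{equation}
\end{Theorem}

To our knowledge this is new even for general compactly supported $f$. It also covers Gaussians, screened potentials such as $e^{-|x|}$, and the soliton $f(x)=-2\cosh^{-2}x$.

Two obstacles have to be removed. The first concerns positivity of $\gamma$. In \cite{DSS} it follows from Furstenberg's theorem and the fact that a compactly supported site must reflect. Here the transfer matrices are dependent, and the soliton does not reflect at any energy when $V_{\rm per}=0$. Moreover, the potential on a half-line may determine all of $\omega$, so that Kotani's non-determinism criterion is unavailable; see \cite{KKS} for early work on this difficulty. Nevertheless we have

\begin{Theorem}[Positivity of the Lyapunov Exponent]\label{pos}
Assume \eqref{model} and \eqref{decay}. The set $Z=\{E\in\R:\gamma(E)=0\}$ has no accumulation point in the open set $\{\gamma<a/4\}\supset Z$. In particular, $Z$ is countable.
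\end{Theorem}

The closest earlier result is that of Avila, Damanik and Zhang \cite{ADZ1}. They proved discreteness of $Z$ for operators in $\ell^2(\Z)$ given by non-constant H\"older functions on subshifts of finite type with a fixed point. From them, and from Viana \cite{V}, we take the strategy of combining Ledrappier's invariance principle \cite{L} with a periodic orbit of small exponent. In our setting it leads to an interval on which all $V_\omega$ are reflectionless. We exclude this by a new argument, which uses the linearity of \eqref{model} and scattering at many distant sites.

The second obstacle is the passage from $\gamma>0$ to localization. For singular distributions this has relied on large deviation or Wegner estimates. On the lattice, localization is known for sampling functions that are locally constant or H\"older and small \cite{ADZ2}, for block factors \cite{DGK}, and in certain monotone cases \cite{PWP}. We know of no such estimates under \eqref{decay} alone, and we show that they are not needed. Call a continuous map $\omega\mapsto V_\omega$ from $\Omega$ to the real functions in $L^1_{\rm loc}(\R)$ \emph{quasi-local} if $V_{T\omega}=V_\omega(\cdot+1)$ and there are $C,a>0$ such that, for all intervals $\Lambda$ and $r\ge1$,
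\begin{equation}\label{ql}
\int_\Lambda|V_\omega-V_{\omega'}|\le Ce^{-ar}\quad\text{if }\omega_n=\omega_n'\text{ whenever }\dist(n,\Lambda)<r .
\end{equation}
By \eqref{decay}, the potential \eqref{model} is quasi-local.

\begin{Theorem}[Positivity Implies Localization]\label{crit}
Let $V_\omega$ be any quasi-local potential. With probability one, the spectral measure of $H_\omega$ is pure point on $\{E:\gamma(E)>0\}$, and \eqref{rate} holds for all eigenvalues in this set.
\end{Theorem}

Neither continuity nor uniform positivity of $\gamma$ is assumed. The idea is as follows. At a fixed energy, Oseledets' theorem shows that almost surely all but finitely many dyadic intervals are good. These events are nearly independent, so the second Borel--Cantelli lemma forces the probabilities of failure to be summable. Good intervals are a notion from multiscale analysis \cite{vDK}, but bare summability is too weak for its usual form. It is enough for us because we weight energies by the spectral measure and never take a union over eigenvalues.

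Two natural strengthenings remain open. One would like Theorem~\ref{main} for every non-zero $f\in L^1(\R)$, but both parts of our proof use exponential decay. Also, our method gives no rate for the probabilities of failure, and we do not extend the dynamical localization theorem of \cite{DSS}.

Section~2 proves Theorem~\ref{pos}. Sections~3 and~4, which are independent of it, contain the fixed energy estimate and its transfer to spectrally typical energies. Theorems~\ref{crit} and~\ref{main} are proved in Section~5. Standard facts on solutions and on cocycles are collected in two appendices.

For $z\in\C^+$ we denote by $u_\pm$ the solutions that are square integrable at $\pm\infty$, with $u_\pm(0)=1$. The Weyl functions $m_\pm=\pm u_\pm'(0)$ have positive imaginary part. So does the trace of the Weyl matrix,
\begin{equation}\label{weyl}
\cM_\omega=\frac{m_+m_--1}{m_++m_-},\qquad
\Im\cM_\omega(E'+i\eta)=\int\frac{\eta\,d\rho_\omega(E)}{(E-E')^2+\eta^2},
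\end{equation}
and $\rho_\omega$ is a maximal spectral measure for $H_\omega$.

\section{Positivity of the Lyapunov Exponent}

In this section $V_\omega$ is given by \eqref{model} and \eqref{decay}.

\subsection{Scattering between two configurations}

For $\omega,\omega'\in\Omega$, the matrix $Y(x)=U_\omega(x,z)^{-1}U_{\omega'}(x,z)$ solves
\begin{equation}\label{ode}
Y'=(V_{\omega'}-V_\omega)\,U_\omega^{-1}\begin{pmatrix}0&0\\1&0\end{pmatrix}U_\omega\,Y .
\end{equation}
If $|V_{\omega'}-V_\omega|\,\|U_\omega\|^2$ is integrable at $\pm\infty$, then $Y(x)$ has a limit $Y^\pm(\omega,\omega')\in{\rm SL}(2,\C)$ there, and
\begin{equation}\label{equiv}
Y^\pm(T^n\omega,T^n\omega')=U_\omega(n,z)\,Y^\pm(\omega,\omega')\,U_{\omega'}(n,z)^{-1}.
\end{equation}
Write $\omega'\sim\omega$ if the two sequences differ in finitely many places. In that case both limits exist as soon as $\|U_\omega(x,z)\|\le Ce^{a|x|/2}$. The \emph{scattering matrix}
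\[
S(\omega,\omega')=Y^-(\omega,\omega')\,Y^+(\omega,\omega')^{-1}
\]
is then the propagator of \eqref{ode} from $+\infty$ to $-\infty$.

Now let $w\in\Omega$ have period $p$. We use Floquet theory as in \cite{Ea}. Put $G=U_w(p,z)$ and $\Delta=\tr G$, and let $e^{p\gamma_w(z)}$ be the spectral radius of $G$. For $w'\sim w$, the matrices $Y^\pm(w,w')$ and $S=S(w,w')$ are analytic on $\{\gamma_w<a/2\}$, and \eqref{equiv} gives
\begin{equation}\label{transl}
S(w,T^{-np}w')=G^{-n}SG^n .
\end{equation}
The \emph{stability intervals} of $w$ are the components of $\{E\in\R:|\Delta(E)|<2\}$. Their union is dense in $\sigma(H_w)$. Near a point of a stability interval, $G$ has eigenvalues $e^{\pm ip\kappa(z)}$, where $\kappa$ is analytic, real for real $z$, and $\Im\kappa=\gamma_w>0$ in $\C^+$. The eigenvectors are $v_\pm=(1,\pm m_\pm^w)^t$, where $m^w_\pm$ are the Weyl functions of $V_w$, continued from $\C^+$. In the basis $v_+,v_-$ we write
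\begin{equation}\label{AB}
S=\begin{pmatrix}A&\tilde B\\ B&\tilde A\end{pmatrix}.
\end{equation}
On a stability interval $v_-=\overline{v_+}$, so that $\tilde A=\bar A$, $\tilde B=\bar B$ and $|A|^2-|B|^2=1$.

For $z\in\C^+$ near such a point, $Y(x)(Y^\pm)^{-1}v_\pm=v_\pm+O(e^{-(a-2\gamma_w)|x|})$ as $x\to\pm\infty$. If $3\gamma_w<a$, this still decays after multiplication by $U_w$. Hence the Weyl functions of $V_{w'}$ satisfy
\begin{equation}\label{jost}
(1,\pm m_\pm)^t\ \text{ is a multiple of }\ Y^\pm(w,w')^{-1}v_\pm .
\end{equation}
For real $z$ the vector on the right is not a multiple of a real vector. So $m_\pm$ continue analytically across the stability intervals of $w$.

We call a potential \emph{reflectionless} on a non-empty open interval $J$ if the function equal to $m_+(z)$ in $\C^+$ and to $-\overline{m_-(\bar z)}$ in $\C^-$ extends analytically across $J$.

\begin{Lemma}\label{refl}
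{\rm(a)} If $V_\omega$ is reflectionless on $J$, then $J\subset\sigma(H_\omega)$.

{\rm(b)} Let $J$ lie in a stability interval of $w$, and let $w'\sim w$. Then $V_{w'}$ is reflectionless on $J$ if and only if $B=0$ on $J$.

{\rm(c)} If this holds for all $w'\sim w$, then every $V_\omega$ is reflectionless on $J$.
\end{Lemma}

\begin{proof}
(a) By the minimum principle the extension has positive imaginary part on $J$. There $\Im\cM_\omega(E+i0)=(1+|m_+|^2)/(2\Im m_+)>0$.

(b) By \eqref{jost}, the identity $m_+=-\overline{m_-}$ says that $(Y^+)^{-1}v_+$ is a multiple of $(Y^-)^{-1}v_+$. This means $B=0$.

(c) The sequences $w'\sim w$ are dense in $\Omega$, and $m_\pm(z)$ are continuous in $\omega$ by Lemma~\ref{compare}. The extensions take values in $\C^+$, so they form a normal family and the property passes to limits.
\end{proof}

\subsection{Absence of a common reflectionless interval}

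The next lemma is where linearity in $\omega$ matters. We place $k$ scatterers at $L,2L,\dots,kL$ and take a difference in each of them. They influence $m_-$ only through their tails, and these small factors multiply. They influence $m_+$ also through a reflected wave, which turns out to be much larger.

\begin{Lemma}\label{spread}
Suppose that every $V_\omega$ is reflectionless on an interval $J$. Then every $V_\omega$ is reflectionless on every stability interval of every periodic $w\in\Omega$.
\end{Lemma}

\begin{proof}
Otherwise Lemma~\ref{refl} gives $w$ of some period $p$, a sequence $w'\sim w$, and $E_1$ in a stability interval of $w$ with $B(E_1)\ne0$. Let $h=V_{w'}-V_w$. For $k\ge2$ and $L\in p\N$ put
\[
V^t=V_w+\sum_{j=1}^kt_j\,h(\cdot-jL).
\]
If $L$ is large and $t\in\{0,1\}^k$, this is one of the potentials $V_\omega$. Let $m^t_\pm$ be its Weyl functions, and set
\[
F_L(z)=\sum_{t\in\{0,1\}^k}\frac{(-1)^{k-|t|}}{m_+^t(z)+i},\qquad |t|=t_1+\dots+t_k .
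\]
This function is analytic and bounded by $2^k$ in $\C^+$.

\emph{Upper bound.} By Lemma~\ref{refl}(a), $J$ contains a compact interval $J'$ of positive length inside a stability interval of $w$. On $J'$ we have $m_+^t=-\overline{m_-^t}$, so $|F_L|$ is unchanged there if $m_+^t$ is replaced by $m_-^t$. For $E\in J'$ the matrices $U_w(x,E)$ are uniformly bounded, and for complex $t$,
\[
\int_{-\infty}^0|V^t-V_w|\le C\sum_{j}|t_j|e^{-ajL}.
\]
Thus, for small $c>0$, the matrix $Y^-$ defined by \eqref{ode} is analytic in $t$ and close to the identity on the polydisc $|t_j|\le ce^{ajL}/k$. Since $\Im m_-^w>0$ on $J'$, formula \eqref{jost} extends $1/(m^t_-(E)+i)$ to an analytic function on this polydisc, bounded by $1$. The alternating sum is the integral of its derivative $\partial_{t_1}\cdots\partial_{t_k}$ over $[0,1]^k$. Cauchy's estimate gives
\[
|F_L(E)|\le C_k\,e^{-aLk(k+1)/2},\qquad E\in J'.
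\]
For $0<y\le1$, the harmonic measure of $J'$ at $E_1+iy$ is at least $c_1y$, with $c_1>0$ independent of $k$. As $\log|2^{-k}F_L|$ is subharmonic and non-positive,
\begin{equation}\label{upper}
\limsup_{L\to\infty}\frac1L\log|F_L(E_1+iy)|\le-c_1a\,y\,\frac{k(k+1)}2 .
\end{equation}

\emph{Lower bound.} Fix $z=E_1+iy$, where $y>0$ is small depending on $k$. Put $\sigma=\Im\kappa(z)$ and $\lambda=e^{2i\kappa(z)L}$. Then $0<\sigma\le c_2y$ with $c_2$ independent of $k$, and $\|U_w(x,z)\|\le Ce^{\sigma|x|}$. By continuity, $B(z)\neq0$ and $|A(z)|>1$. By \eqref{transl}, the scattering matrix of $h(\cdot-jL)$ is
\[
S_j=\begin{pmatrix}A&\lambda^{-j}\tilde B\\ \lambda^jB&\tilde A\end{pmatrix}.
\]
Cut $[0,\infty)$ at the points $(j+\frac12)L$, $1\le j<k$, into cells $I_1,\dots,I_k$. Compare the coefficient of \eqref{ode} for $V^t$, restricted to $I_j$, with the coefficient on all of $\R$ for $V_w+t_jh(\cdot-jL)$. Their difference involves each translate of $h$ only at distance at least $L/2$ from its center. It therefore has $L^1$ norm $O(e^{2k\sigma L-(a-2\sigma)L/2})$. All propagators of the second equation are $O(e^{2k\sigma L})$, being conjugates by $G^{jL/p}$ of those for $V_w+t_jh$. If $y$ is small enough, Gronwall's inequality shows that the propagator for $V^t$ from $+\infty$ to $0$ is
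\[
(Y^+)^{-1}=S_1^{t_1}\cdots S_k^{t_k}+O(e^{-aL/4}),
\]
and also $e^{-aL/4}=o(|\lambda|^k)$ as $L\to\infty$.

Let $\psi_0(\zeta)=\zeta$ and $\psi_1(\zeta)=(B+\tilde A\zeta)/(A+\tilde B\zeta)$. The first coordinate of $S_1^{t_1}\cdots S_k^{t_k}v_+$ tends to $A^{|t|}$. The ratio of the second to the first is
\[
\zeta_t=\lambda\psi_{t_1}\bigl(\lambda\psi_{t_2}(\cdots\lambda\psi_{t_k}(0)\cdots)\bigr).
\]
By \eqref{jost}, $1/(m_+^t+i)=\Phi(\zeta_t)+o(|\lambda|^k)$, where
\[
\Phi(\zeta)=\Bigl(\frac{m_+^w-\zeta m_-^w}{1+\zeta}+i\Bigr)^{-1},\qquad\Phi'(0)\ne0 .
\]
Now $\psi_1(0)=B/A$ and $\psi_1'(0)=A^{-2}$. So changing $t_k$ from $0$ to $1$ changes $\zeta_t$ by $\lambda^k(B/A)\prod_{j<k}A^{-2t_j}\,(1+O(\lambda))$. Summing over the other $t_j$ with signs, we get
\[
F_L(z)=\lambda^k\Bigl(\Phi'(0)\frac BA\,(A^{-2}-1)^{k-1}+o(1)\Bigr).
\]
The constant is non-zero. Hence $L^{-1}\log|F_L(z)|\to-2k\sigma\ge-2kc_2y$. This contradicts \eqref{upper} if we first choose $k$ with $c_1a(k+1)>4c_2$, and then choose $y$.
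\end{proof}

The following is a version of the theorem of Borg and Hochstadt \cite{H}. We include a proof for $L^1_{\rm loc}$ potentials.

\begin{Lemma}\label{borg}
If a real $p$-periodic $V\in L^1_{\rm loc}$, $p\in\N$, has the same spectrum $\Sigma$ as $V_{\rm per}$, then $V$ is $1$-periodic.
\end{Lemma}

\begin{proof}
The Lyapunov exponents of the two periodic potentials are continuous on $\C$, harmonic off $\Sigma$ and zero on $\Sigma$. By the asymptotics of the discriminant, both equal $|\Im\sqrt z|+O(1)$. The modulus of their difference is thus a bounded subharmonic function on $\C$, and so it vanishes. For $z\notin\Sigma$, let $\tau(z)$ be the Floquet multiplier of $V_{\rm per}$ with $|\tau|<1$. The corresponding multiplier of $V$ has modulus $|\tau|^p$, and both are positive near $-\infty$. Hence the monodromy matrix $G$ of $V$ has eigenvalues $\tau^{\pm p}$.

The functions $s_n=(\tau^n-\tau^{-n})/(\tau-\tau^{-1})$ are polynomials in the discriminant $\tau+\tau^{-1}$. The zeros of $s_p$ occur where the latter equals $2\cos(\pi j/p)$, $0<j<p$. They are simple and interior to $\Sigma$, and $\tr G=2(-1)^j$ there. So they are closed gaps of $V$, at which $G=(-1)^jI=-s_{p-1}I$. Therefore $R=(G+s_{p-1}I)/s_p$ is entire, of order at most $1/2$. It has the eigenvectors $(1,\pm m_\pm)^t$ of $G$, with eigenvalues $\tau^{\pm1}$.

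Let $U$ be the transfer matrix of $V$ over $[0,1]$, and let $(P_1,P_2)$ be the first row of $UR^{-1}$. Then $P_1\pm m_\pm P_2=\tau^{\mp1}u_\pm(1)$. As $z\to i\infty$, one has $u_\pm'/u_\pm=\pm i\sqrt z+o(1)$ locally uniformly in $x$ \cite{At}, and likewise $\tau\sim e^{i\sqrt z}$. Thus $P_1\to1$ and $P_2\to0$, and by symmetry the same holds as $z\to-i\infty$. The Phragm\'en--Lindel\"of theorem gives $P_1\equiv1$ and $P_2\equiv0$, so $u_+(1)=\tau u_+(0)$. Applied to all translates of $V$, this yields $u_+(x+1)=\tau u_+(x)$. Hence $V=z+u_+''/u_+$ is $1$-periodic.
\end{proof}

\begin{Proposition}\label{nocommon}
There is no interval on which all $V_\omega$ are reflectionless.
\end{Proposition}

\begin{proof}
Otherwise Lemmas~\ref{spread} and~\ref{refl}(a) show that all periodic $w\in\Omega$ give the same spectrum. Compare $w=0$ with the indicator function of $p\Z$. By Lemma~\ref{borg}, $f_p=\sum_nf(\cdot-np)$ is $1$-periodic. The integral of $|f_p|$ over any unit interval is then at most $\|f\|_1/p$. But $f_p\to f$ in $L^1_{\rm loc}$ as $p\to\infty$, so $f=0$, a contradiction.
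\end{proof}

\subsection{Energies where $\gamma$ vanishes}

Matrices act on the projective line $P(\R^2)$, and hence on probability measures on it.

\begin{Lemma}\label{inv}
Let $\gamma(E)=0$. There are a set $\Omega_0$ of full measure and probability measures $\fm_\omega$ on $P(\R^2)$ such that $S(\omega,\omega')\fm_\omega=\fm_\omega$ whenever $\omega,\omega'\in\Omega_0$ and $\omega'\sim\omega$.
\end{Lemma}

\begin{proof}
The homeomorphism $(\omega,v)\mapsto(T\omega,U_\omega(1,E)v)$ of $\Omega\times P(\R^2)$ has an invariant probability measure projecting to $\p$. Its conditional measures satisfy $U_\omega(1,E)\fm_\omega=\fm_{T\omega}$ almost surely.

Let $\omega^*$ be $\omega$ with its entries of negative index replaced by $0$. By \eqref{ql}, $\int_n^{n+1}|V_\omega-V_{\omega^*}|\le Ce^{-an}$ for $n\ge0$. Lemma~\ref{block}(c) gives an integrable $n(\omega)$ with $\|U_\omega(x,E)\|\le e^{ax/4}$ for $x\ge n(\omega)$. We use \eqref{gron} up to $n(\omega)$, and \eqref{ode} beyond it. This shows that $c(\omega)=Y^+(\omega,\omega^*)^{-1}$ exists and that $\log\|c(\omega)\|\le C(1+n(\omega))$. The conjugated cocycle
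\[
c(T\omega)U_\omega(1,E)c(\omega)^{-1}=\lim_{x\to\infty}U_{(T\omega)^*}(x,E)^{-1}U_{\omega^*}(x+1,E)
\]
is therefore log-integrable with exponent zero, and it depends only on $\omega^*$. By Theorem~\ref{led}, $c(\omega)\fm_\omega$ depends only on $\omega^*$ for $\omega$ in a $T$-invariant set of full measure.

For $\omega,\omega'$ in this set with $\omega^*=\omega'^*$ we have $Y^+(\omega,\omega')=c(\omega)^{-1}c(\omega')$, and so $Y^+(\omega,\omega')\fm_{\omega'}=\fm_\omega$. By \eqref{equiv}, this extends to pairs that agree for all large $n$. The same argument for $T^{-1}$, with the same $\fm_\omega$, applies to $Y^-$. Combining the two identities proves the lemma.
\end{proof}

\begin{Lemma}\label{per}
Let $\gamma(E_0)<a/4$. There are an open interval $O\ni E_0$ and a periodic $w\in\Omega$ with $\gamma_w\le a/4$ on $O$ such that the following holds. For each $E\in O\cap Z$, some probability measure on $P(\R^2)$ is invariant under $G$ and under all $S(w,w')$, $w'\sim w$.
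\end{Lemma}

\begin{proof}
Take $O,\ell,R,\varphi$ from Lemma~\ref{block}(a) with $\epsilon=a/4$, and put $\varphi_j=\varphi\circ T^{j\ell}$. Repeat a random word of length $p=N\ell$ periodically. The expected average of $\varphi_0,\dots,\varphi_{N-1}$ on the resulting sequence tends to $\E\varphi<a\ell/4$ as $N\to\infty$. So there is a periodic $w$ for which this average is below $a\ell/4$, and then $\gamma_w\le a/4$ on $O$.

Fix $E\in O\cap Z$. We claim that, for some $C_*$, the set
\[
\Omega_*=\{\omega:\|U_\omega(x,E)\|\le C_*e^{a|x|/4}\text{ for all }x\}
\]
meets every neighborhood of $w$ in positive measure. Given $n>R$, let $j_1$ be the least integer with $j_1\ell>n+R$. Consider the three events
\[
\max_{|i|\le n}|\omega_i-w_i|<\delta,\qquad
\sum_{j=j_1}^{j_1+m-1}\varphi_{\pm j}(\omega)\le C_0+\frac{a\ell m}4\quad\text{for all }m\ge1 .
\]
They are independent, and the first has positive probability. By the ergodic theorem so do the other two, for a constant $C_0$ independent of $n$. For small $\delta$, the first event implies $\sum_{|j\ell|\le n-R}|\varphi_j(\omega)-\varphi_j(w)|\le1$. The number of indices $j$ not yet accounted for is bounded independently of $n$. Thus \eqref{blocksum} proves the claim.

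Let $w^1,\dots,w^r$ agree with $w$ outside a finite set $F$. For almost every $\omega$, almost every resampling of $\omega$ on $F$ lies in the set $\Omega_0$ of Lemma~\ref{inv}. Hence there are $\omega^{(n)}\in\Omega_0\cap\Omega_*$ tending to $w$, and $\omega^{(n),i}\in\Omega_0$ tending to $w^i$, which agree with $\omega^{(n)}$ outside $F$. The coefficients of \eqref{ode} for these pairs are dominated by $Ce^{a|x|/2}\sum_{j\in F}|f(x-j)|$. So $S(\omega^{(n)},\omega^{(n),i})\to S(w,w^i)$, and any weak limit of $\fm_{\omega^{(n)}}$ is invariant under $S(w,w^1),\dots,S(w,w^r)$.

By compactness, the probability measures invariant under all $S(w,w')$ form a non-empty compact convex set. By \eqref{transl}, $G$ maps this set into itself, and so has a fixed point in it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pos}]
Suppose that $Z$ accumulates at $E_0$ with $\gamma(E_0)<a/4$. Take $O$ and $w$ from Lemma~\ref{per}. Let $O'$ be the component of $\{E\in\R:\gamma_w(E)<a/2\}$ containing $E_0$. From any point of a spectral gap, $|\Delta|$ decreases monotonically towards one of the edges. Hence $O'$ contains a stability interval $J$ of $w$.

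Fix $w'\sim w$ and let $\theta=\tr(GSG^{-1}S^{-1})$. Where $\Delta\ne\pm2$, write $S$ as in \eqref{AB} in an eigenbasis of $G$. One computes $\theta=2-(\Delta^2-4)B\tilde B$, and therefore
\begin{equation}\label{theta}
(\theta-2)(\theta-\Delta^2+2)=(\Delta^2-4)^2A\tilde AB\tilde B .
\end{equation}
The left side is analytic on $O'$.

We show that it vanishes at every $E\in O\cap Z$ with $\Delta(E)\notin\{0,\pm2\}$. Let $\fm$ be the measure from Lemma~\ref{per}. If $|\Delta|>2$, then $\fm$ is carried by the two eigenlines of $G$. So $S$ maps some eigenline to an eigenline, and one of its entries vanishes. If $0<|\Delta|<2$, every orbit of $G$ in $P(\R^2)$ has at least three points. A measure preserved by an unbounded subset of ${\rm SL}(2,\R)$ is carried by at most two points. So the stabilizer of $\fm$ is compact, hence abelian, and $B=0$.

These energies accumulate at $E_0$, so \eqref{theta} vanishes on all of $O'$. On $J$ its right side is $(\Delta^2-4)^2|A|^2|B|^2$ with $|A|\ge1$. Thus $B=0$ on $J$ for every $w'\sim w$. By Lemma~\ref{refl}, all $V_\omega$ are reflectionless on $J$, contrary to Proposition~\ref{nocommon}.
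\end{proof}

\section{The Fixed Energy Estimate}

From now on $V_\omega$ is any quasi-local potential. Fix $g>0$. For $\Lambda=[s,t]$, a complex $q\in L^1(\Lambda)$ and $u\in W^{2,1}(\Lambda)$, put
\[
R_q(x)=e^{-g(x-s)}|\bu(s)|+e^{-g(t-x)}|\bu(t)|+\int_\Lambda e^{-g|x-y|}\,|(-u''+qu)(y)|\,dy .
\]
We say that $\Lambda$ is \emph{$D$-good for $q$} if $|\bu(x)|\le DR_q(x)$ for all such $u$ and all $x\in\Lambda$. This is a closed condition on $q$. It expresses an exponential dichotomy, and the next lemma is the familiar stability of dichotomies.

\begin{Lemma}\label{stable}
If $\Lambda$ is $D$-good for $q$ and $\int_\Lambda|q-\tilde q|\le1/(2D)$, then $\Lambda$ is $2D$-good for $\tilde q$.
\end{Lemma}

\begin{proof}
Let $u\ne0$. Then $R_{\tilde q}>0$ and $R_{\tilde q}(y)\le e^{g|x-y|}R_{\tilde q}(x)$. With $b=\max_\Lambda|\bu|/R_{\tilde q}$ we get
\[
R_q(x)\le R_{\tilde q}(x)+\int_\Lambda e^{-g|x-y|}|q-\tilde q|\,|u|\,dy\le\Bigl(1+\frac b{2D}\Bigr)R_{\tilde q}(x).
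\]
Hence $b\le D+b/2$.
\end{proof}

Fix a power of two $M\ge32$, and set
\begin{equation}\label{param}
\epsilon=\frac{\min(a,g)}{100M},\qquad D_j=e^{\epsilon2^j},\qquad\eta_j=D_j^{-4},\qquad r_j=\frac{2^j}M .
\end{equation}
Then
\begin{equation}\label{small}
e^{-ar_j}\le D_j^{-100},\qquad e^{-gr_j/2}\le D_j^{-50},\qquad 2^j\sqrt{\eta_j}=o(D_j^{-1}).
\end{equation}
Let $p_j(E)$ be the probability that $[0,2^j]$ is not $D_j$-good for $V_\omega-E$. It is unchanged by integer translations of the interval. In the following proof we pass from almost sure convergence to summability along dyadic blocks, a classical device in the theory of the strong law of large numbers.

\begin{Proposition}\label{summ}
If $\gamma(E)>g$, then $\sum_jp_j(E)<\infty$.
\end{Proposition}

\begin{proof}
Write $\ell=2^j$ and $\Lambda_j=[4\ell,5\ell]$. By Oseledets' theorem there are, almost surely, solutions $\phi_1,\phi_2$ with Wronskian $W(\phi_1,\phi_2)=1$ such that $\log|\boldsymbol\phi_1(x)|=-\gamma(E)x+o(x)$ and $\log|\boldsymbol\phi_2(x)|=\gamma(E)x+o(x)$ as $x\to+\infty$. For all large $j$, then,
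\[
|\boldsymbol\phi_1(x)|\,|\boldsymbol\phi_2(y)|\le\tfrac14D_je^{-g(x-y)}\qquad(4\ell\le y\le x\le5\ell).
\]
Any $u$ satisfies $\bu=W(u,\phi_2)\boldsymbol\phi_1+W(\phi_1,u)\boldsymbol\phi_2$. With $h=-u''+(V_\omega-E)u$, the two Wronskians have derivatives $h\phi_2$ and $-h\phi_1$. Integrate the first from the left endpoint of $\Lambda_j$ and the second from the right endpoint. This shows that, almost surely, $\Lambda_j$ is $\frac14D_j$-good for $V_\omega-E$ for all large $j$.

Let $\omega^{(j)}$ agree with $\omega$ for $3\ell<n<6\ell$ and vanish elsewhere. Let $\mathcal F_j$ be the event that $\Lambda_j$ is not $\frac12D_j$-good for $V_{\omega^{(j)}}-E$. These events are independent. By \eqref{ql} and Lemma~\ref{stable}, almost surely only finitely many occur. The second Borel--Cantelli lemma gives $\sum_j\p(\mathcal F_j)<\infty$. By Lemma~\ref{stable} again, $p_j(E)\le\p(\mathcal F_j)$ for large $j$.
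\end{proof}

\section{The Decoupling Estimate}

By Lemma~\ref{compare}, $\rho_\omega$ depends vaguely continuously on $\omega$. Define measures on $\Omega\times\R$ and on $\R$ by
\[
dQ(\omega,E)=d\rho_\omega(E)\,d\p(\omega),\qquad\nu=\E\rho_\omega .
\]
We have $\int(1+E^2)^{-1}d\nu=\E\Im\cM_\omega(i)<\infty$. Fix a non-empty compact set $X\subset\R$ with
\begin{equation}\label{X}
\sup_{E\in X}\sum_jp_j(E)<\infty .
\end{equation}
Below, $j$ is large, and constants may depend on $X$, $g$ and $M$.

An interval of length $2^j$ is \emph{regular} for $(\omega,E)$ if it is $4D_j$-good for $V_\omega-E$. The pair $(\omega,E)$ is \emph{$(j,L)$-screened} if
\begin{equation}\label{screen}
|\cM_\omega(E'+i\eta_j)-\cM_{\omega'}(E'+i\eta_j)|\le\eta_j
\end{equation}
whenever $|E'-E|\le\sqrt{\eta_j}$ and $\omega'_n=\omega_n$ for $|n|\le L$. Both conditions define closed sets of pairs. Screening says that the variables in $[-L,L]$ determine the spectral measure near $E$ at resolution $\eta_j$.

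\begin{Lemma}\label{scr}
{\rm(a)} For each $j$ there is $L\in\N$ such that all of $\Omega\times X$ is $(j,L)$-screened.

{\rm(b)} Let $j$ be large and $E\in X$. Suppose that each of $[0,L-r_j]$ and $[-L+r_j,0]$ contains an interval that is regular for $(\omega,E)$, of length $2^i\in[r_j,2^j]$. Then $(\omega,E)$ is $(j,L)$-screened.
\end{Lemma}

\begin{proof}
Part (a) follows from the uniform continuity in Lemma~\ref{compare}. For (b), let $z=E'+i\eta_j$. By \eqref{small} and Lemma~\ref{stable}, the two intervals are $8D_j$-good for $V_\omega-z$. By \eqref{apriori}, at their midpoints $x_\pm$ we have
\[
|\bu_\pm(x_\pm)|\le CD_je^{-gr_j/2}\eta_j^{-1}\le CD_j^{-45}.
\]
By \eqref{ql}, $\int_{x_-}^{x_+}|V_\omega-V_{\omega'}|\le CD_j^{-100}$. Lemma~\ref{compare} now bounds the left side of \eqref{screen} by $CD_j^{-21}\le\eta_j$.
\end{proof}

\begin{Proposition}\label{dec}
There is a summable sequence $(\delta_j)$ with the following property. Let $j$ be large and $L>0$. Let $\Lambda$ have integer endpoints, length $2^j$, and distance at least $r_j$ from $[-L,L]$. Then
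\[
Q\{(\omega,E):E\in X,\ (\omega,E)\text{ is $(j,L)$-screened},\ \Lambda\text{ is not regular}\}\le\delta_j .
\]
\end{Proposition}

\begin{proof}
Call this set $\mathcal A$. Write $\eta=\eta_j$, and let $X'$ be the closed $\sqrt\eta$-neighborhood of $X$. Let $\hat\omega$ be $\omega$ with its entries in $[-L,L]$ replaced by $0$. Let $\mathcal F(E')$ be the event that $\Lambda$ is not $2D_j$-good for $V_{\hat\omega}-E'$. From \eqref{ql}, \eqref{small} and Lemma~\ref{stable} we get two facts. First, if $(\omega,E)\in\mathcal A$ and $|E'-E|\le\sqrt\eta$, then $\omega\in\mathcal F(E')$. Second,
\begin{equation}\label{PF}
\p(\mathcal F(E'))\le p_j(E'')\qquad\text{if }|E''-E'|\le3\sqrt\eta .
\end{equation}

Let $\mathcal S(E')$ be the set of $\omega$ for which \eqref{screen} holds at $E'$ for all $\omega'$ agreeing with $\omega$ on $[-L,L]$. The kernel $\eta/((E-E')^2+\eta^2)$ has integral at least $1$ over $|E'-E|\le\sqrt\eta$. So \eqref{weyl} and Fubini's theorem give
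\[
Q(\mathcal A)\le\int_{X'}\E\bigl[1_{\mathcal F(E')}1_{\mathcal S(E')}\Im\cM_\omega(E'+i\eta)\bigr]\,dE' .
\]
Now let $\omega'$ agree with $\omega$ on $[-L,L]$ and be sampled afresh elsewhere. It has law $\p$ and is independent of $\mathcal F(E')$. On $\mathcal S(E')$ we may replace $\Im\cM_\omega$ by $\Im\cM_{\omega'}+\eta$, and then drop the factor $1_{\mathcal S(E')}$. This yields
\[
Q(\mathcal A)\le\int_{X'}\p(\mathcal F(E'))\Bigl(\eta+\int\frac{\eta\,d\nu(E)}{(E-E')^2+\eta^2}\Bigr)dE' .
\]
The term $\eta$ and the region $|E-E'|>\sqrt\eta$ contribute at most $C\sqrt\eta$. For the rest, let $E^*$ be the leftmost point of $X$ nearest to $E$. If $E'\in X'$ and $|E-E'|\le\sqrt\eta$, then $|E^*-E'|\le3\sqrt\eta$, so \eqref{PF} applies with $E''=E^*$. Hence
\[
Q(\mathcal A)\le\delta_j:=C\sqrt{\eta_j}+\pi\int_{\dist(E,X)\le2}p_j(E^*)\,d\nu(E).
\]
The map $E\mapsto E^*$ does not depend on $j$. Thus $\sum\delta_j<\infty$ by \eqref{X}.
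\end{proof}

\section{Proof of the Main Theorems}

\begin{proof}[Proof of Theorem~\ref{crit}]
Keep $g$, $M$ and $X$ as above.

\emph{A chain of regular intervals.} Take $j_0$ large, and let $L_0$ be given by Lemma~\ref{scr}(a) for $j=j_0$. For $j\ge j_0$ put
\[
\Lambda_j=[L_0+4\cdot2^j,\ L_0+5\cdot2^j].
\]
Let $\mathcal G$ be the set of $(\omega,E)\in\Omega\times X$ for which all the intervals $\pm\Lambda_j$ are regular. For a pair outside $\mathcal G$, consider the first $j$ at which this fails. If $j=j_0$, the pair is $(j,L_0)$-screened. If $j>j_0$, it is $(j,L_0+3\cdot2^j)$-screened, by Lemma~\ref{scr}(b) applied to $\pm\Lambda_{j-1}$. In either case Proposition~\ref{dec} applies to $\pm\Lambda_j$. Therefore
\begin{equation}\label{chain}
Q\bigl((\Omega\times X)\setminus\mathcal G\bigr)\le2\sum_{j\ge j_0}\delta_j .
\end{equation}

\emph{Overlapping regular intervals.} Put $\Lambda_j'=[8r_j,8r_j+2^j]$. For large $j$, the interval $\Lambda_i$ with $2^i=r_j$ lies in $[0,6r_j]$. So every pair in $\mathcal G$ is $(j,7r_j)$-screened. By Proposition~\ref{dec} and the first Borel--Cantelli lemma, for $Q$-almost every pair in $\mathcal G$ the intervals $\pm\Lambda_j'$ are regular for all large $j$. These intervals do not depend on $j_0$. Letting $j_0\to\infty$ in \eqref{chain}, we obtain the same conclusion $Q$-almost everywhere on $\Omega\times X$.

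\emph{Decay of solutions.} For such a pair, let $u$ be a polynomially bounded solution of $-u''+V_\omega u=Eu$. By \eqref{gron}, $\bu$ is polynomially bounded too. For $2^{j-2}\le|x|\le2^{j-1}$ and large $j$, regularity of $\pm\Lambda_j'$ gives
\[
|\bu(x)|\le C2^{Cj}D_je^{-g(|x|-8r_j)} .
\]
Since $2^j\le4|x|$, \eqref{param} implies
\begin{equation}\label{limsup}
\limsup_{|x|\to\infty}\frac{\log|\bu(x)|}{|x|}\le-g\Bigl(1-\frac{33}M\Bigr).
\end{equation}
By Proposition~\ref{summ} and inner regularity of $\nu$, countably many compact sets satisfying \eqref{X} cover $\{\gamma>g\}$ up to a $\nu$-null set. So \eqref{limsup} holds for $Q$-almost every pair with $\gamma(E)>g$. Let $M\to\infty$, and let $g$ run through the positive rationals. We find that, almost surely, for $\rho_\omega$-almost every $E$ with $\gamma(E)>0$, the left side of \eqref{limsup} is at most $-\gamma(E)$ for every polynomially bounded solution.

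For $\rho_\omega$-almost every $E$ there is a non-zero polynomially bounded solution \cite[Section C.5]{Si}. Hence $\rho_\omega$-almost every $E$ in $\{\gamma>0\}$ is an eigenvalue. Every eigenvalue is an atom of $\rho_\omega$, so the upper bound holds for all eigenfunctions with $\gamma(E)>0$. The matching lower bound follows from $|\bu(0)|\le\|U_\omega(x,E)\|\,|\bu(x)|$ and Lemma~\ref{block}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For an ergodic operator in one dimension, a fixed energy is almost surely not an eigenvalue \cite{CL}. By Theorem~\ref{pos} the set $Z$ is countable, so $\rho_\omega(Z)=0$ almost surely. Theorem~\ref{crit} covers all other energies.
\end{proof}

\appendix

\section{Estimates for Solutions and Weyl Functions}

For a quasi-local potential, $\int_x^{x+1}|V_\omega|$ is bounded uniformly in $x$ and $\omega$. For $z$ in a bounded set, all solutions therefore obey
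\begin{equation}\label{gron}
|\bu(x)|\le Ce^{C|x-y|}|\bu(y)|,\qquad|\bu(x)|^2\le C\int_{x-1}^{x+1}|u|^2;
\end{equation}
see \cite[Lemmas A.1 and A.3]{DSS}. Let $\eta=\Im z\in(0,1]$ and $s=\sum_{n\ge0}\sup_{[n,n+1]}|\bu_+|^2$. Since $\Im m_+=\eta\int_0^\infty|u_+|^2$, we get $1+|m_+|^2\le s\le C\eta^{-1}\Im m_+$. The same holds on the left half-line. Consequently
\begin{equation}\label{apriori}
\Im m_\pm\ge c\eta,\qquad|m_\pm|^2\le\sum_{n\ge0}\ \sup_{\pm[n,n+1]}|\bu_\pm|^2\le C\eta^{-2}.
\end{equation}

\begin{Lemma}\label{compare}
Let $z$ be as above and $x_-\le0\le x_+$. Let $u_\pm$ be the Weyl solutions for $\omega$. When $\omega$ is replaced by $\omega'$, each of $m_+(z)$, $m_-(z)$ and $\cM(z)$ changes by at most
\[
C\eta^{-6}\Bigl(|\bu_+(x_+)|+|\bu_-(x_-)|+\int_{x_-}^{x_+}|V_\omega-V_{\omega'}|\Bigr).
\]
These functions are uniformly continuous in $\omega$, locally uniformly in $z\in\C^+$.
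\end{Lemma}

\begin{proof}
Let $\tilde u_+$ and $\tilde m_+$ belong to $\omega'$. The Wronskian $W(u_+,\tilde u_+)$ equals $\tilde m_+-m_+$ at $0$, and its derivative is $(V_{\omega'}-V_\omega)u_+\tilde u_+$. By \eqref{apriori},
\[
|m_+-\tilde m_+|\le C\eta^{-1}|\bu_+(x_+)|+C\eta^{-2}\int_0^{x_+}|V_\omega-V_{\omega'}|,
\]
and similarly for $m_-$. The derivatives $\partial\cM/\partial m_\pm=(m_\mp^2+1)/(m_++m_-)^2$ are $O(\eta^{-4})$ on the convex region $\Im m_\pm\ge c\eta$, $|m_\pm|\le C/\eta$. This proves the bound. For continuity, note that \eqref{apriori} provides, for each $L\ge1$, points $x_\pm\in\pm[0,L]$ with $|\bu_\pm(x_\pm)|\le C\eta^{-1}L^{-1/2}$.
\end{proof}

\section{Cocycles and the Invariance Principle}

The following upper bounds are standard. Part (b) goes back to Craig and Simon \cite{CS}.

\begin{Lemma}\label{block}
{\rm(a)} Let $\gamma(E_0)<\epsilon$. There are a bounded open interval $O\ni E_0$, integers $\ell,R\geq1$, and a continuous function $\varphi\ge0$ of $(\omega_n)_{|n|\le R}$ with $\E\varphi<\epsilon\ell$, such that for all $\omega$, $x$ and $E\in O$,
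\begin{equation}\label{blocksum}
\log\|U_\omega(x,E)\|\le C+\sum_j\varphi(T^{j\ell}\omega).
\end{equation}
The sum runs over those $j$ for which $[j\ell,(j+1)\ell]$ lies between $0$ and $x$.

{\rm(b)} Almost surely, $\limsup_{|x|\to\infty}|x|^{-1}\log\|U_\omega(x,E)\|\le\gamma(E)$ for all $E\in\R$.

{\rm(c)} Let $\gamma(E)<\epsilon$. The least $n\in\N$ such that $\|U_\omega(x,E)\|\le e^{\epsilon|x|}$ for all $|x|\ge n$ has finite expectation.
\end{Lemma}

\begin{proof}
Choose $\ell$ and $\delta>0$ with $\E\log\|U_\omega(\ell,E_0)\|+2\delta<\epsilon\ell$. Put $\varphi(\omega)=\delta+\log\|U_{\omega^R}(\ell,E_0)\|$, where $\omega^R$ agrees with $\omega$ on $[-R,R]$ and vanishes elsewhere. If $R$ is large and $O$ is small, uniform continuity gives $\E\varphi<\epsilon\ell$ and $\log\|U_\omega(\ell,E)\|\le\varphi(\omega)$ on $O$. Submultiplicativity and \eqref{gron} prove (a).

The bounded variables $\varphi(T^{j\ell}\omega)$ split into finitely many i.i.d.\ sequences. So (c) follows from \eqref{blocksum} and Hoeffding's inequality. For (b), cover each set $\{\gamma<\epsilon\}$, $\epsilon$ rational, by countably many intervals $O$, and apply the law of large numbers.
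\end{proof}

\begin{Theorem}[Ledrappier \cite{L}; see also \cite{AV}]\label{led}
Let $\mathsf A:\Omega\to{\rm SL}(2,\R)$ be a measurable function of $(\omega_n)_{n\ge0}$. Assume that $\log\|\mathsf A\|$ is integrable and that the cocycle generated by $\mathsf A$ over $T$ has Lyapunov exponent zero. Let $\fm_\omega$ be a measurable family of probability measures on $P(\R^2)$ with $\mathsf A(\omega)\fm_\omega=\fm_{T\omega}$ almost surely. Then $\fm_\omega$ agrees almost surely with a function of $(\omega_n)_{n\ge0}$.
\end{Theorem}

\end{document}
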